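\documentclass[12pt,leqno]{article}
\usepackage{enumerate,a4wide,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\mb}{\overline{\mu}}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sel}{\mathrm{Sel}}
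\newcommand{\Katz}{\mathrm{Katz}}
\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ha}{\mathrm{Ha}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\pf}{{\bf Proof. }}
\newcommand{\qed}{\hspace*{.5cm}\hfill$\Box$\medskip}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Galois representations over finite rings\\
and Katz modular forms of weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\rho$ be a two-dimensional, residually absolutely irreducible
representation of $G_\QQ$ over a finite local ring of residue
characteristic~$p$. We prove that $\rho$ comes from a Katz eigenform of
weight one and level prime to~$p$ if and only if it is odd and unramified
at~$p$, and we determine the smallest level. There is no restriction
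on~$p$. The hardest case is that of dihedral reduction in
characteristic~$2$, where level lowering at auxiliary primes takes the
place of Taylor--Wiles patching.
\end{abstract}

\section{Introduction}

Serre's conjecture, as refined by Edixhoven in \cite{E1}, predicts that an
odd irreducible mod~$p$ representation of $G_\QQ$ which is unramified
at~$p$ belongs to a Katz eigenform of weight one whose level is the
conductor. For dihedral representations this is the central case of the
main theorem of Wiese \cite{W1}; his other cases follow from weight and
level lowering. For $p>2$ the prediction now holds in general, by Khare and
Wintenberger \cite{KW} together with \cite{E1}, and Calegari \cite{C1} has
sketched an argument for the remaining cases with $p=2$.

The present paper replaces the coefficient field by an arbitrary finite
local ring~$A$ of residue characteristic~$p$. Let
$\rho:G_\QQ\to\GL_2(A)$ be continuous, with reduction~$\rb$. We call $\rho$
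{\em odd} if complex conjugation has determinant $-1$ in~$A$. We write
$G_l\supset I_l$ for a decomposition group and its inertia group at~$l$. A
character $\mu:G_l\to A^*$ is called a {\em quotient character} of $\rho$
at~$l$ if $\det(x,x')=0$ for any two columns $x,x'$ taken from the matrices
$\rho(g)-\mu(g)$, $g\in G_l$. Over a field this says that $\mu$ is a
quotient of $\rho|_{G_l}$. Let $\sw_l$ be the Swan conductor of $\rb$
at~$l$, and put $N_\rho=\prod_{l\ne p}l^{n_l}$, where
$$n_l=\begin{cases}
0&\text{if $\rho$ is unramified at $l$,}\\
\sw_l+1&\text{if $\rho$ is ramified at $l$ and has an unramified quotient character,}\\
\sw_l+2&\text{otherwise.}\end{cases}$$
If $A$ is a field, $N_\rho$ is the usual conductor. We say that $\rho$
{\em comes from} a normalised cuspidal eigenform $f$ (for all $T_n$ and all
diamond operators) if $a_l(f)=\tr\rho(\Frob_l)$ for almost all primes~$l$.

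\begin{thm}\label{main}
Let $p$ be any prime, $A$ a finite local ring of residue characteristic~$p$
and $\rho:G_\QQ\to\GL_2(A)$ a continuous representation with absolutely
irreducible reduction.
\begin{enumerate}[(a)]
\item If $\rho$ is odd and unramified at $p$, there is a normalised
eigenform $f\in\cS_1(\Gamma_1(N_\rho),\det\rho,A)_\Katz$ with
$a_l(f)=\tr\rho(\Frob_l)$ for all primes $l\nmid N_\rho$, including $l=p$.
\item If $\rho$ comes from an eigenform in $\cS_1(\Gamma_1(N),A)_\Katz$
with $p\nmid N$, then $\rho$ is odd and unramified at~$p$, and $N_\rho$
divides~$N$.
\end{enumerate}
\end{thm}

The proof also shows that the weight one Hecke algebra is the universal
ring of odd deformations unramified at~$p$ (theorem~\ref{RT}). A question
of this kind was raised by Wiese in \cite{W2}, on the evidence of an
example with $p=2$.

Let us compare this with earlier work. For $p>2$, integral $R=\TT$ theorems
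in weight one are due to Calegari and Geraghty \cite{CG} in minimal level,
and to Calegari \cite{C2} for deformations that are reducible at the
ramified primes. Deo and Wiese \cite{DW} treat cases in which the universal
deformation is itself dihedral. Unramifiedness at~$p$ in part~(b) is known
(\cite{W2}, \cite{CG}, \cite{CS}). What is new in theorem~\ref{main} is
part~(a) for $p=2$ over rings that are not fields and, for every~$p$, the
exact level without local hypotheses. We do not treat reducible reductions.
Part~(a) is false for them, as the trivial representation over $\FF_2$
shows.

As in \cite{W2}, \cite{CG} and \cite{C1}, we adjoin an eigenvalue of
$\Frob_p$ and pass to ordinary forms of higher weight. Following Snowden
\cite{Sn}, we use the Cohen--Macaulay property of local deformation rings
to reduce the integral statement to the finiteness of an ordinary
deformation ring. The main difficulty is this finiteness for $p=2$ and
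dihedral~$\rb$, where Taylor--Wiles primes do not suffice. Allen \cite{A}
studied that situation by the method of Skinner and Wiles, but had to
exclude imaginary quadratic fields in which $2$ splits, such as
$\QQ(\sqrt{-23})$. We impose Steinberg conditions at auxiliary primes until
no non-constant deformation over a power series ring in characteristic~$2$
is left, and then remove these primes. This plan goes back to Khare
\cite{Kh}, and Thorne \cite{T1} used such primes for dihedral
representations with $p$ odd. We rely on two recent preprints: \cite{T2}
for modularity in characteristic zero, and \cite{EGPZ} for a convenient
form of finiteness under the Taylor--Wiles hypothesis. Both results are
stated where they are used.

Section~2 contains the choice of the auxiliary primes, section~3 the
deformation theory and section~4 the results on oldforms.
Theorem~\ref{main} is proved in section~5, and section~6 draws the
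consequences for Hecke algebras.

\section{Dihedral representations}

In this section $\FF$ is a sufficiently large finite field of
characteristic~$2$, and $\rb:G_\QQ\to\SL_2(\FF)$ is absolutely irreducible,
unramified at~$2$ and induced from a character $\chi$ of a quadratic
field~$K$. The discriminant $D$ of $K$ is odd. We choose a basis in which
$G_K$ acts by the {\em rotations} $\mathrm{diag}(\chi,\chi^{-1})$, which
have odd order, and in which $s=\mat0110$ is one of the remaining elements
of the image, the {\em reflections}. Let $S_0$ be the set of primes at
which $\rb$ ramifies. The letter $Q$ always denotes a finite set of primes
$l\ge5$ outside $S_0$ that are inert in~$K$.

\begin{prop}\label{rigid}
There is a set $Q$ with the following property. Let $\FF'$ be a finite
extension of $\FF$ and $\rho:G_\QQ\to\SL_2(\FF'[[t]])$ a continuous lift
of~$\rb$, unramified outside $S_0\cup Q\cup\{2\}$. Suppose that $\rho$ has
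an unramified quotient character at~$2$ and that $\rho(G_l)$ is unipotent
for all $l\in Q$. Then $\rho$ has finite image.
\end{prop}

The proof needs some preparation. Let $\FF_0$ be the field generated by the
traces of~$\rb$, and $W$ the $\FF_0$-span of the reflections. This is a
plane of antidiagonal matrices, on which $G_\QQ$ acts by conjugation, and
$\FF_2[G_\QQ]\to\End_{\FF_0}(W)$ is onto. The determinant is an invariant
quadratic form on~$W$. Its polar form $\langle\,,\rangle$ is alternating
and gives perfect pairings $\langle\,,\rangle_v$ on the spaces
$H^1(\QQ_v,W)$. For $d\in\QQ_v^*$ put $[d]_v=0$ if $d$ is a square and
$[d]_v=1$ otherwise.

If $\rb(G_v)$ is generated by a reflection $s_v$, then $W$ is free over
$\FF_0[\langle s_v\rangle]$. So $H^1(\QQ_v,W)\cong H^1(K_v,\FF_0)$, and
restriction to $K_v$ is injective. If moreover $v$ is an odd prime, we call
$v$ {\em special}. We then let $\st_v\in H^1(\QQ_v,W)$ be the class of
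$x\cdot s_v$, where $x:G_v\to\FF_2$ is any character that is non-trivial on
$G_{K_v}$. By class field theory, its restriction to $K_v$ is
\begin{equation}\label{st}
K_v^*\to W,\qquad \alpha\mapsto[\Norm(\alpha)]_v\,s_v .
\end{equation}
At a prime $v\in S_0$ that is not special, $\rb(G_v)$ contains a
non-trivial rotation, so that $H^1(\QQ_v,W)=0$. Let $Q^+$ be the union of
$Q$ and the special primes in~$S_0$; the latter divide~$D$. Let $\Sel_Q$ be
the space of classes $w\in H^1(\QQ,W)$ that are unramified outside
$T=S_0\cup Q\cup\{2,\infty\}$ and satisfy $w_v=f_v(w)\,\st_v$, with some
$f_v(w)\in\FF_0$, for all $v\in Q^+$.

\begin{lem}\label{quad}
There are quadratic forms $\fq_v$ on $H^1(\QQ_v,W)$ with polar forms
$\langle\,,\rangle_v$, vanishing on unramified classes for primes
$v\notin S_0$, such that $\sum_v\fq_v(w)=0$ for $w\in H^1(\QQ,W)$ and
$\fq_v(\st_v)=[-D]_v$ for special $v\notin S_0$.
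\end{lem}

\pf
Let $Z$ be the $\FF_0$-span of the rotations. The pairs
$(X,Y)\in W\times Z$ with $\tr Y=\det X$ form a group under
$(X,Y)(X',Y')=(X+X',Y+Y'+XX')$. It is a $G_\QQ$-equivariant central
extension of $W$ by $\FF_0$, with commutator $\langle\,,\rangle$ and
endomorphisms $(X,Y)\mapsto(cX,c^2Y)$. Hence the connecting map
$H^1(W)\to H^2(\FF_0)$ is a quadratic form whose polar form is the cup
product (see \cite{PR}, section~2). Its local invariants define
the~$\fq_v$. They vanish on unramified classes, and the sum formula is the
reciprocity law for the Brauer group.

Let $v\notin S_0$ be special and $\eta$ the character of $K_v$. A lift of
$s_v$ generates a cyclic group of order~$4$, which is inverted by~$s_v$. So
$x\cdot s_v$ is mapped to $x\cup x+\eta\cup x=x\cup(-D)$. As $x$ is
ramified, the invariant is $[-D]_v$.
\qed

\begin{lem}\label{move}
Let $V$ be a Lagrangian subspace of $H^1(\QQ_2,W)\oplus H^1(\RR,W)$ for the
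bilinear pairing, and $\lambda_1,\dots,\lambda_r$ linear forms on~$V$. Let
$d_1,\dots,d_r\in\QQ^*$ be such that $-D,d_1,\dots,d_r$ are independent
modulo squares. Then there is a set $Q$ such that localisation is an
isomorphism $\Sel_Q\to V$ and
$$\sum_{v\in Q^+}f_v(w)[d_i]_v=\lambda_i(w)
\qquad\text{for all $w\in\Sel_Q$ and all $i$.}$$
\end{lem}

\pf
Let $M$ be obtained by adjoining $\sqrt{-1}$ and the $\sqrt{d_i}$ to the
field cut out by~$\rb$. Fix $g_0\in G_\QQ$ with $\rb(g_0)=s$ that moves
$\sqrt{-1}$. Given any~$Q$, let $\cG\subset H^1(\QQ,W)$ consist of the
classes unramified outside~$T$. The rotations form a normal subgroup of odd
order of $\Gal(M|\QQ)$ without invariants on~$W$, so $\cG$ embeds into
$\Hom(G_M,W)$. The image of $G_M\to\Hom_{\FF_0}(\cG,W)$ is stable under
$\End_{\FF_0}(W)$, and is therefore everything. For special $l\notin T$ and
$w\in\cG$ one has
$\langle\st_l,w\rangle_l=\langle s_l,w(\Frob_l)\rangle$, and this vanishes
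only if $w_l=0$. Thus Cebotarev's theorem gives:
\begin{itemize}
\item[$(*)$] For every linear form $\phi$ on $\cG$ there is a prime
$l\ge5$ outside $T$, with Frobenius $g_0$ in~$M$, such that
$\langle\st_l,w\rangle_l=\phi(w)$ for all $w\in\cG$.
\end{itemize}
Such a prime is inert in $K$ and has $[-D]_l=0$, and
$\epsilon_i=[d_i]_l$ depends only on~$g_0$.

The inert Frobenius elements generate $\Gal(M|\QQ)$. So we can start with a
set $Q$ for which the vectors $([-D]_v,[d_1]_v,\dots,[d_r]_v)$, $v\in Q$,
span $\FF_2^{r+1}$. Let $\Sel_Q^V\subset\Sel_Q$ be the preimage of~$V$. If
it contains some $w\ne0$, take $l$ from $(*)$ with $w_l\ne0$. For
$w'\in\Sel^V_{Q\cup\{l\}}$, reciprocity gives $\langle w',w\rangle_l=0$,
whence $w'_l=0$. So $\Sel^V_{Q\cup\{l\}}$ is a proper subspace of
$\Sel_Q^V$. Repeating this, we reach a set $Q_1$ with $\Sel_{Q_1}^V=0$.

Let $u_1,\dots,u_m$ be a basis of~$V$. Choose $c_{jv}\in\FF_0$, for
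$v\in Q_1$, with
$$\sum_vc_{jv}[-D]_v=\sqrt{\fq_2(u_j)+\fq_\infty(u_j)},\qquad
\sum_vc_{jv}[d_i]_v=\lambda_i(u_j)+\epsilon_i .$$
Let $\tilde u_j$ be the family of local classes equal to $u_j$ at $2$ and
$\infty$, to $c_{jv}\st_v$ at $v\in Q_1$, and to zero elsewhere. These
families are mutually orthogonal, and $\sum_v\fq_v(\tilde u_j)=0$. We adjoin
primes $l_1,\dots,l_m$ one after another, taking $l_j$ from $(*)$ with
$\phi=\langle\tilde u_j,\cdot\rangle$. By Poitou--Tate duality there is a
class $w_j$ which equals $\tilde u_j$ on the current set~$T$, is unramified
outside $T\cup\{l_j\}$, and is $\st_{l_j}+u$ at~$l_j$, with $u$ unramified.
Lemma~\ref{quad} gives
$0=\fq_{l_j}(w_j)=\langle\st_{l_j},u\rangle_{l_j}$, so $u=0$. For $i<j$ the
class $w_i$ vanishes at~$l_j$, since
$\langle\tilde u_j,\tilde u_i\rangle=0$.

With $Q=Q_1\cup\{l_1,\dots,l_m\}$, the $w_j$ thus lie in $\Sel_Q$, map to
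the~$u_j$ and satisfy the required formula. It remains to see that they
span. After subtracting a combination of them, a class $w\in\Sel_Q$
vanishes at every~$l_j$. It then lies in $\Sel_{Q_1}$ and is orthogonal to
every $\tilde u_j$. Hence $w\in\Sel_{Q_1}^V=0$.
\qed

\begin{lem}\label{norms}
There are an element $\alpha_2\in K^*$ that is a unit outside $2D$ and, if
$K$ is real, an element $\alpha_1\in K^*$ that is a unit outside~$D$, with
the following properties. If $K$ is real, $-D$ and $\Norm(\alpha_1)$ are
independent modulo squares. If $2$ splits in~$K$, then $-D$ and all the
$\Norm(\alpha_i)$ are independent modulo squares.
\end{lem}

\pf
Let $\Sigma$ consist of $\infty$, the $r$ ramified primes and $m$ split
primes, and let $E$ be the group of $\Sigma$-units of~$K$. Put $\iota=1$ if
$K$ is imaginary and $\iota=0$ otherwise. The Herbrand quotient of $E$ is
$2^{r+\iota-1}$. Moreover $H^1(\Gal(K|\QQ),E)=0$, because every invariant
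ideal prime to $\Sigma$ has a rational generator. So $\Norm(E)$ has index
$2^{r+\iota-1}$ in the $\Sigma$-units of~$\QQ$, and its dimension modulo
squares is $2+m-\iota$. It contains the non-square $-D$. Now take $m=0$ and
$m=1$.
\qed

{\bf Proof of proposition \ref{rigid}.}
{\em The choice of $Q$.} Let $e_1,e_2,e_3\in H^1(\QQ_2,\FF_2)$ be the
characters belonging to $\sqrt{-1},\sqrt5,\sqrt2$. Their only non-zero cup
products are $e_1\cup e_1$ and $e_2\cup e_3=e_3\cup e_2$. We define a
Lagrangian $V_2\subset H^1(\QQ_2,W)$ according to $\rb(\Frob_2)$.
\begin{enumerate}[(i)]
\item It is a non-trivial rotation. Then $H^1(\QQ_2,W)\otimes\FF$ is the
sum of two lines, corresponding to the two matrix entries. Let $V_2$ be a
line different from both.
\item It is a reflection $s_2$. Then $H^1(\QQ_2,W)$ has dimension~$4$. The
image of $H^1(\QQ_2,\FF_0)s_2$ is a Lagrangian plane, and so is the span of
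$e_1s_2$ and the unramified line. Let $V_2$ be a common Lagrangian
complement.
\item It is trivial. Choose $s'\in W$ with $\langle s,s'\rangle=1$. The map
$\Theta:e_1\mapsto e_2\mapsto e_3\mapsto e_1+e_2$ is self-adjoint and has
the irreducible characteristic polynomial $X^3+X+1$. Let
$V_2=\{us+\Theta(u)s'\mid u\in H^1(\QQ_2,\FF_0)\}$.
\end{enumerate}
In case (iii) we also need a linear form $\lambda_2$ on~$V_2$. Let
$\alpha_2'$ be the conjugate of $\alpha_2$, and let $g_2\in G_2$ correspond
to $\alpha_2/\alpha_2'\in\QQ_2^*$ under the Artin map. Write
$g_2=\varphi^hg_1$ with a Frobenius element~$\varphi$ and $g_1\in I_2$. Put
$\kappa=h/2+e_1(g_1)\in\FF_2$ if $h$ is even, and $\kappa=0$ otherwise. The
three eigenlines of $\Theta$ give three lines that span
$V_2\otimes\overline{\FF}_2$. On each of them $w\mapsto\sqrt{\det w(g_2)}$
is linear. Let $\beta$ be the linear form with these three restrictions. It
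is defined over $\FF_0$ by Galois invariance. Put $w^0=e_1s+e_2s'$. Choose
a non-zero linear form $\gamma$ in~$u$, defined over $\FF_2$, with
$\beta(w^0)+\gamma(w^0)\ne\kappa$, and set $\lambda_2=\beta+\gamma$. As the
eigenlines are conjugate over~$\FF_2$, the form $\gamma$ vanishes on none
of them.

If $K$ is imaginary, then $H^1(\RR,W)=0$ and we take $V=V_2$. If $K$ is
real, then $H^1(\RR,W)=W$, and we take $V=V_2\oplus\FF_0s$ and write
$w_\infty=\xi s$. In that case we put
$\lambda_1=(1+[\Norm(\alpha_1)]_\infty)\xi$, and in case (iii) we extend
$\lambda_2$ to $V$ by adding $[\Norm(\alpha_2)]_\infty\xi$. Let $Q$ be
given by lemma~\ref{move} for $V$, for those $\lambda_i$ that have been
defined, and for $d_i=\Norm(\alpha_i)$.

{\em The class of a lift.} Let $\rho=\mat abcd$ be as in the statement. By
the theorem of Schur--Zassenhaus and the Frattini argument, we may assume
that its image contains the constant rotations and an antidiagonal lift
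of~$s$. If $g\in I_v\cap\ker\rb$, then $\rho(g)$ is unipotent. For $v=2$
this holds by assumption, and for odd $v$ it holds because $\rho(I_v)$ is
finite, by Grothendieck's monodromy argument. If $b$ and $c$ vanish on
$G_K$, then $\rho$ is induced from a character with finite image on all
inertia groups, and class field theory finishes the proof.

Otherwise let $n\ge1$ be the least valuation of $b$ and $c$ on~$G_K$. We
shall derive a contradiction. Let $\rho_0(g)$ be the diagonal part of
$\rho(g)$ for $g\in G_K$ and the antidiagonal part for $g\notin G_K$. Then
$\rho_0$ is a homomorphism modulo $t^{2n}$. So
$w=t^{-n}(\rho\rho_0^{-1}-1)\bmod t$ is a cocycle with values in
$W\otimes\FF'$, and $a_1=a/\chi$ is a character of $G_K$ modulo $t^{n+1}$,
of $2$-power order. The class of $w$ is non-zero, since $w\neq0$ and $w$
vanishes on the constant rotations. From now on congruences are modulo
$t^{n+1}$. If $g\in\ker\rb$ and $\rho(g)$ is unipotent, then $a=d$ and
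$(a+1)^2=bc$ at~$g$, whence
\begin{equation}\label{root}
a_1(g)\equiv1+t^n\sqrt{\det w(g)}.
\end{equation}

The group $\rho(G_v)$ is unipotent for every $v\in Q^+$. Indeed, for
$v\mid D$ it centralises the image of inertia, which is generated by a
unipotent involution. So $\rho=1+f\cN$ on $G_v$, with an additive character
$f$ and a nilpotent matrix $\cN$ lifting $1+s_v$. Restricting to $K_v$, we
see that $w_v$ is a multiple of $\st_v$. Thus $w\in\Sel_Q\otimes\FF'$, and
by (\ref{st}) and (\ref{root}) the local component of $a_1$ at $v$ is
$\alpha\mapsto1+t^nf_v(w)[\Norm(\alpha)]_v$.

At the other primes $v\in S_0$ we have $w_v=0$, so $a_1$ is unramified
by~(\ref{root}). If such a $v$ divides~$D$, then $\rb|_{I_v}$ is absolutely
irreducible, so $\rho(G_v)$ is finite, and (\ref{root}) shows that $a_1$ is
trivial on all of $G_{K_v}$. At the real places (\ref{root}) applies to
complex conjugation. The reciprocity law for $a_1$ and $\alpha_i$ therefore
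reads
\begin{equation}\label{rec}
\prod_{\mathfrak p\mid2}a_{1,\mathfrak p}(\alpha_i)\equiv
1+t^n\big(\lambda_i(w)+[\Norm(\alpha_i)]_\infty\,\xi\big),
\end{equation}
with $\xi=0$ for imaginary~$K$.

{\em The component at $2$ vanishes.} Let $\mu$ be the quotient character
at~$2$, and let the primitive vector $(x,y)$ span the corresponding stable
line. On $I_2$ we have $\rho=1+t^nf\mat{xy}{x^2}{y^2}{xy}$ with a
homomorphism $f:I_2\to\FF'[[t]]$. In case~(i), $x$ or $y$ is divisible
by~$t$. Then $w_2$ lies on one of the two excluded lines, so $w_2=0$.

In the other cases $\mu$ is trivial modulo~$t$. Suppose that $\mu\ne1$.
Since $\widehat\ZZ$ has cohomological dimension one, $f$ extends to a
cocycle on $G_2$ with values in $\FF'[[t]](\mu^{-2})$. The cocycle
relation, read at the first order at which $\mu^{-2}\ne1$, shows that its
reduction modulo~$t$ has zero cup product with the unramified
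character~$e_2$. Hence
\begin{equation}\label{flat}
\text{if $\mu\ne1$, then $w|_{I_2}$ is $e_1$ times an element of
$W\otimes\FF'$.}
\end{equation}
If $\mu=1$, then $\rho(G_2)$ is unipotent. In case~(ii) it follows that
$w_2$ lies in the first excluded plane if $\mu=1$, and in the second if
$\mu\ne1$. Again $w_2=0$.

In case (iii), suppose that $w_2=us+\Theta(u)s'\ne0$. Formula (\ref{rec})
says that $a(g_2)\equiv1+t^n\lambda_2(w_2)$. If $\mu=1$, the values of $w$
on $G_2$ are proportional, so $u$ is an eigenvector of~$\Theta$. Then
$a(g_2)\equiv1+t^n\beta(w_2)$ by~(\ref{root}), which contradicts
$\gamma(w_2)\ne0$. If $\mu\ne1$, then $u$ and $\Theta(u)$ lie in the span
of $e_1$ and $e_2$ by~(\ref{flat}). So $w_2=\theta w^0$ with $\theta\ne0$,
and we may take $x$ and $y$ to be $1$ modulo~$t$. Stability of the line
means that $(a+d)xy=by^2+cx^2$ on~$G_2$. Hence $a+d\equiv t^n\theta e_2$,
and $ad\equiv1$ gives $a(\varphi)^2\equiv1+t^n\theta$. If $h$ is odd, then
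$a(g_2)-1$ has valuation $n/2$, which is impossible. If $h$ is even, then
$a(g_2)\equiv1+t^n\theta\kappa$, which contradicts
$\lambda_2(w^0)\ne\kappa$.

So $w_2=0$ in all cases, and $a_1$ is unramified above~$2$. If $K$ is real,
(\ref{rec}) for $\alpha_1$ now gives $\xi=0$. Thus $w$ maps to zero in
$V\otimes\FF'$, and its class is zero. This is the desired contradiction.
\qed

\section{On deformation rings}

Now let $p$ be any prime and $\rb:G_\QQ\to\GL_2(\FF)$ an odd, absolutely
irreducible representation that is unramified at~$p$. We assume that the
finite field $\FF$ contains all eigenvalues. We write $\cO$ for its ring of
Witt vectors and $\varepsilon$ for the $p$-adic cyclotomic character.

Fix a finite set $S$ of primes containing $p$ and the ramified primes, a
subset $S'\ni p$, and an unramified quotient character $\mb_v$ of $\rb$ at
each $v\in S'$. Let $\Lambda$ be a complete Noetherian local $\cO$-algebra
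with residue field~$\FF$, and $\delta:G_\QQ\to\Lambda^*$ an odd lift of
$\det\rb$ that is unramified outside~$S$. We denote by $R$ the
$\Lambda$-algebra classifying deformations of $\rb$ that are unramified
outside $S$ and have determinant~$\delta$, together with unramified
quotient characters $\mu_v$ lifting $\mb_v$ for $v\in S'$. The {\em fibre}
$R/\fm_\Lambda R$ does not depend on $(\Lambda,\delta)$.

For $v\in S$ let $R_v$ classify lifts of $\rb|_{G_v}$, together with $\mu_v$
if $v\in S'$, whose determinant equals $\delta$ {\em on $I_v$}. Let
$R_\infty$ classify lifts of complex conjugation with trace~$0$ and
determinant~$-1$. It is a flat hypersurface of relative dimension~$2$. For
odd $p$, the essential case of the next lemma is due to Snowden \cite{Sn}.

\begin{lem}\label{local}
The ring $R_v$ is flat over $\Lambda$, and its fibre is Cohen--Macaulay of
dimension~$e$, where $e=4$ for $v\ne p$ and $e=5$ for $v=p$.
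\end{lem}

\pf
For $v\ne p$ the fibre has dimension at most~$4$. Indeed, it is finite over
the unrestricted lifting ring modulo~$p$, which has dimension~$4$ by
\cite{Sh}, theorem~2.5. If $v\notin S'$, obstruction theory presents $R_v$
with $1+\dim Z^1(G_v,\mathfrak{sl}_2)$ variables and
$\dim H^2(G_v,\mathfrak{sl}_2)$ relations. The difference is~$4$, so $R_v$
is a relative complete intersection.

Let $v\in S'$, and put $B_g=\rho(g)-\mu_v(g)$ and $\nu=\mb_v^{-2}\det\rb$.
If some $B_g$ has a unit entry, the columns of all $B_g$ span a stable line
with quotient~$\mu_v$. This is the case if $\nu\ne1$. Then $R_v$ has a
presentation with $3+\dim Z^1(G_v,\nu)$ variables and $\dim H^2(G_v,\nu)$
relations, where the first three variables describe the line and the
diagonal entries of Frobenius. The difference is~$e$, and there is no
relation for $v=p$. So we conclude as before.

If $\nu=1$, we twist so that $\mb_v=1$. Lifts then factor through the
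maximal pro-$p$ quotient of~$G_v$. This group has generators
$g_1,\dots,g_{m-1}\in I_v$ and $g_m=\Frob_v$, and $h\le1$ relations, where
$m+3-h=e$. Because $B_{gg'}=B_g\rho(g')+\mu_v(g)B_{g'}$, the condition on
$\mu_v$ is the vanishing of the $2\times2$ minors of the $2\times2m$ matrix
$X=(B_{g_1}|\cdots|B_{g_m})$. Let $\cA$ be the analogue of $R_v$ for the
free pro-$p$ group on the~$g_i$. It is obtained from the generic
determinantal ring by adjoining the variable $\mu_v(g_m)$, completing, and
imposing $\tr B_{g_i}=\delta(g_i)-1$ for $i<m$.

The determinantal ring is flat, with Cohen--Macaulay fibre of dimension
$2m+1$. In this fibre the $m-1$ trace equations cut out a cone. It is the
image of a vector bundle of rank $m+1$ over $\mathbb P^1$, and isomorphic
to that bundle away from the vertex. So the equations form a regular
sequence, and the cone is integral. Hence $\cA$ is flat, and its fibre
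$\overline\cA$ is a Cohen--Macaulay domain of dimension $m+3$. This settles
the case $h=0$.

If there is a relation $r$, then $m\ge2$. We have $\mu_v(r)=\det\rho(r)=1$
in~$\cA$, so $\tr B_r=0$. The form $\det(B_rx,x')$ is therefore symmetric,
and it vanishes if $x'$ is a column of~$X$. It defines a map
$$M=\mathrm{Sym}^2(\mathrm{coker}\,X)\longrightarrow\cA$$
with cokernel $R_v$. For the generic matrix, the symmetric square of the
cokernel has a free resolution of length $2m-1$ (\cite{Ei}, theorem~A2.10).
So the fibre $\overline M$ is a maximal Cohen--Macaulay
$\overline\cA$-module of rank one. Moreover $B_r\ne0$ in $\overline\cA$. To
see this, consider triangular lifts to $\FF[[t]]$ whose diagonal characters
are distinct and unramified. The cocycles for their ratio have rank $m$ on
the free group, but only rank $m-1$ on~$G_v$. It follows that
$\overline M\to\overline\cA$ is injective. Thus $R_v$ is flat, and its
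fibre has dimension and depth $m+2=e$.
\qed

\begin{prop}\label{present}
One has $R=P/(r_1,\dots,r_j)$, where $P$ is a power series ring over the
completed tensor product of the $R_v$, $v\in S\cup\{\infty\}$, and $j$ is
the dimension of the fibre of~$P$. In particular, if the fibre of $R$ is
finite, then $R$ is finite and flat over~$\Lambda$.
\end{prop}

\pf
We follow Kisin's method \cite{Ki}, with a modification for $p=2$. Framing
at the places in $S\cup\{\infty\}$ adds $4|S|+3$ variables to~$R$, and this
is also the relative dimension of the tensor product. So it suffices to
present the framed ring over the tensor product with no more relations than
variables.

Let $H^i_c$ be the cohomology of the mapping fibre of the restriction from
global cochains, unramified outside $S\cup\{\infty\}$, to the local
cochains at these places. The number of variables is $\dim H^1_c(\ad\rb)$,
and obstruction classes embed the dual of the space of relations into
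$H^2_c(\ad\rb)$. The Poitou--Tate sequence and the Euler characteristic
formulae give
$$\dim H^2_c(\ad\rb)-\dim H^1_c(\ad\rb)=\dim H^0(\QQ,\ad\rb(1)).$$
This is $0$ for odd $p$, as $\rb$ is unramified at~$p$, and it is $1$ for
$p=2$.

Let $p=2$. We must show that the obstruction classes lie in a proper
subspace. If we compute them with set-theoretic lifts of
determinant~$\delta$, we see that their traces in $H^2_c(\FF)$ come from
local characters that are unramified at all $v\in S$ and trivial
at~$\infty$. On the other hand, the scalar class of $-1$ in
$H^1(\QQ_2,\ad\rb)$ is ramified, hence non-zero. By local duality there is
a class in $H^1(\QQ_2,\ad\rb)$ whose trace is non-trivial on
$-1\in\QQ_2^*$. By the reciprocity law for $-1$, the trace of its image in
$H^2_c(\ad\rb)$ is not of the above kind.

If the fibre of $R$ is finite, the $r_i$ form a regular sequence in the
Cohen--Macaulay fibre of the flat algebra~$P$. This gives the last
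statement.
\qed

We need one local ring explicitly. Let $p=2$, and let $l\in S'$ be an odd
prime at which $\rb$ and $\delta$ are unramified and $\rb(\Frob_l)$ is a
reflection as in section~2. Then there is a stable line. A generator
$\sigma_l$ of tame inertia acts as $1+y_l\cN$, where $\cN$ is the nilpotent
matrix with upper right entry~$1$ that kills this line. The tame relation
gives
\begin{equation}\label{yz}
R_l=P_l/(y_lz_l),\qquad z_l=\det\rho(\Frob_l)-l\,\mu_l(\Frob_l)^2,
\end{equation}
with $P_l$ formally smooth of relative dimension~$5$. For a set $Q$ of such
primes we put $R^\st=R/(z_l\mid l\in Q)$. Since $P_l/(z_l)$ satisfies the
conclusion of lemma~\ref{local}, proposition~\ref{present} also applies
to~$R^\st$.

Let $N$ be the product over $l\in S-\{p\}$ of $l^{\sw_l+1}$ for $l\in S'$
and of $l^{\sw_l+2}$ for $l\notin S'$. We shall work in one of two
settings.
\begin{enumerate}[(A)]
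\item The weight $k\ge3$ is odd and $1$ modulo $p-1$, the group is
$\Gamma_1(N)$, the ring $\Lambda$ is the local factor of
$\cO[(\ZZ/N\ZZ)^*]/([-1]+1)$ belonging to $\det\rb$, and $\delta$ is
$\varepsilon^{k-1}$ times the tautological character.
\item We have $p=2$ and $\det\rb=1$, the weight is $k=2$, the group is
$\Gamma_0(2N)$, and $\Lambda=\cO$, $\delta=\varepsilon$.
\end{enumerate}
In both settings $\Lambda$ is reduced, finite and flat over~$\cO$. Let
$\TT$ be the local factor, possibly zero, of the full cuspidal Hecke
algebra over $\cO$ that belongs to $\rb$ and to the eigenvalues
$T_v=\mb_v(\Frob_v)$ for $v\in S'$ and $T_l=0$ for $l\in S-S'$.

Let us recall what local-global compatibility says about~$\TT$. A newform
lifting $\rb$ has conductor exponent $\sw_l+2-d$ at $l\neq p$, where $d$ is
the dimension of the inertia coinvariants. On its oldforms with exponent
$\sw_l+2$, the operator $T_l$ has $d$ unit eigenvalues and the simple
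eigenvalue~$0$. So $T_l=0$ in $\TT$ for $l\in S-S'$. With exponent
$\sw_l+1$, either $d=1$ and $T_l$ is Frobenius on the coinvariants, or
$d=2$ and $T_l$ satisfies the characteristic polynomial of Frobenius. In
both cases $\Frob_l\mapsto T_l$ is a quotient character. At $p$ the forms
are ordinary. The quotient character sends $\Frob_p$ to the unit root of
$X^2-T_pX+p^{k-1}\langle p\rangle$ in setting~(A), and to $T_2$ in
setting~(B). We thus have a surjection $R\to\TT$.

\begin{prop}\label{modular}
If the fibre of $R$ is finite, then $R\to\TT$ is an isomorphism. In
setting~(B) with $S'=Q\cup\{2\}$, if $R^\st/2R^\st$ is finite, then $R^\st$
is flat and reduced, and its $\Qpbar$-points are points of $\TT$ that are
new at all $l\in Q$.
\end{prop}

\pf
We treat both rings together. They are finite and flat by
proposition~\ref{present}, so we may invert~$p$.

Thorne (\cite{T2}, second theorem of the introduction) proves for every $p$
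that a continuous, irreducible, odd, finitely ramified representation
$G_\QQ\to\GL_2(\Qpbar)$ is modular if at $p$ it is potentially crystalline
and ordinary with Hodge--Tate weights $\{0,1\}$. Let $\Gamma$ be the Galois
group of the cyclotomic $\ZZ_p$-extension. Replace $\Lambda$ by
$\Lambda[[\Gamma]]$ and multiply $\delta$ by the tautological character.
The fibre does not change, so the new deformation ring is finite and flat
over $\cO[[\Gamma]]$. The points whose determinant is $\varepsilon$ times a
character of finite order ramified at~$p$ are therefore Zariski dense.
Thorne's theorem applies to them, and they come from ordinary forms of tame
level dividing~$N$. Hence every point occurs in Hida's ordinary Hecke
algebra. By the control theorem \cite{H}, each $\Qpbar$-point $x$ of the
original ring comes from a newform $f$ of weight~$k$. The local conditions
show that $f$ contributes to~$\TT$. If $z_l(x)=0$, then $f$ is new at~$l$,
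by the Weil bound.

Let $R_x$ be the local factor at $x$ after extending scalars to $\Qpbar$.
The deformation of $\rho_f$ to $R_x$ has constant determinant. It is
ordinary at~$p$, hence de Rham. Since the local components of $f$ are
generic, the tangent space for such deformations is
$H^1_f(\QQ,\ad^0\rho_f)$. Newton and Thorne (\cite{NT}, theorem~5.4) show
that this group is zero unless $f$ has complex multiplication by a subfield
of $\QQ(\zeta_{p^\infty})$. That cannot happen, as $\rb$ is absolutely
irreducible and unramified at~$p$. So the deformation is constant, and so
is $\mu_v$ whenever $\rho_f$ is ramified at~$v$. This shows that $R^\st$ is
reduced. In general $R_x$ is a quotient of a local factor of
$\bigotimes_l\Qpbar[X]/(\det(X-\rho_f(\Frob_l)))$, where $l$ runs through
the primes of $S'$ at which $\rho_f$ is unramified. This factor acts
faithfully on the oldforms of $f$ through the~$T_l$. Hence $R\to\TT$ is
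injective.
\qed

\section{On oldforms}

In this section we prepare the changes of level. They rest on a relative
form of Wiles' numerical criterion, whose proof is adapted from
\cite{dSRS}.

\begin{lem}\label{crit}
Let $P$ be a Cohen--Macaulay local ring with a system of parameters
$x_1,\dots,x_n$. Put $f_i=\sum_ja_{ij}x_j$ and $\Delta=\det(a_{ij})$. Let
$B$ be an Artinian quotient of $P/(f)$. If multiplication by $\Delta$ is an
injective map $P/(x)\to B$, then $B=P/(f)$.
\end{lem}

\pf
Write $B=P/I$. By prime avoidance, we can change the $a_{ij}$ by elements
of $\fm_PI$ so that the new elements $f_i'$ form a system of parameters.
The new determinant $\Delta'$ is congruent to $\Delta$ modulo~$I$. As both
sequences are regular, $\Delta'$ generates the annihilator of $(x)$ in
$P/(f')$. If $I/(f')$ were non-zero, it would thus contain a non-zero
element $\Delta'u$. But $\Delta u\in I$ forces $u\in(x)$, and then
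$\Delta'u\in(f')$. Hence $I=(f')\subset(f)+\fm_PI$, and $I=(f)$ by
Nakayama's lemma.
\qed

For the rest of the section we are in setting~(B). Let $H$ be the summand
of $T_2J_0(2N)\otimes\cO$ belonging to~$\TT$. Let $L\subset H$ come from
the formal group of the N\'eron model over~$\ZZ_2$. All forms that occur
are ordinary, so this part of the formal group is of multiplicative type.
Hence $L$ is a saturated submodule of half the rank, and over the Witt
vectors of $\overline\FF_2$ it is functorially isomorphic to the
corresponding summand of the Lie algebra. The Weil pairing, twisted by the
Atkin--Lehner involution, is perfect on $H$ and identifies $H/L$ with the
$\cO$-dual of~$L$.

Let $C$ be the dual of this summand of the Lie algebra. By the description
of the semistable model of $X_0(2N)$, it is the lattice of those forms $f$
belonging to $\TT$ for which $f$ and $w_2f$ have integral $q$-expansions.
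The following is a version of \cite{Wi}, lemma~2.2.

\begin{lem}\label{multone}
The $q$-expansion map is injective on $C/2C$, and $L$ is free of rank one
over~$\TT$.
\end{lem}

\pf
Let $f\in C$ have $q$-expansion divisible by~$2$. The form $g=T_2f+w_2f$ is
integral and has level~$N$, so $w_2g=2g(q^2)$. Therefore $T_2f$ and
$w_2T_2f=w_2g-f$ are both divisible by~$2$, that is, $T_2f\in2C$. As $T_2$
is a unit, $f\in2C$. It follows that $(C/2C)[\fm_\TT]$ has dimension at
most one. So the faithful module dual to $C$ is cyclic.
\qed

We shall use Ihara's lemma in the following form. For $l\nmid2N$ and
$r=1,2$, the sum of the degeneracy maps
$J_0(2N)[2]^{r+1}\to J_0(2Nl^r)[2]$ is injective on the part belonging
to~$\rb$. For $r=1$ this is proved in \cite{R1} on the level of group
cohomology. The case $r=2$ follows (compare \cite{Wi}, lemma~2.5). Indeed,
in the limit over all levels at~$l$, a relation $v_0+v_1+v_2=0$ involves
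classes fixed by the stabilisers of three consecutive vertices of the tree.
Then $v_0$ is fixed by the stabilisers of the first vertex and of the last
edge, which generate a group containing $\SL_2(\QQ_l)$. Taking invariants
recovers the cohomology at finite level, because $\rb$ is irreducible. So
$v_0=0$ by the case $r=1$, and then also $v_1=v_2=0$.

\begin{prop}\label{old}
Let $\rb$ and $Q$ be as in section~2, with $S=S_0\cup Q\cup\{2\}$ and
$S'=Q\cup\{2\}$. Then $\TT/(\prod_{l\in Q}y_l)$ is torsion-free.
\end{prop}

\pf
For $U\subset Q$ let $H_U$, $L_U$, $C_U$ be the modules obtained with $U$
in place of~$Q$. The element $y_l$ is a matrix entry of the Galois
representation, which we can define over the subalgebra generated by the
Hecke operators away from~$S$. So $y_l$ acts on all these modules and
commutes with the degeneracy maps. Fix $l\in U$ and put $U'=U-\{l\}$. After
inverting~$2$, the element $y_l$ is zero on the $l$-old part of $H_U$ and
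invertible on the $l$-new part. Let $\iota_l:H_{U'}^2\to H_U$ and
$\pi_l:H_U\to H_{U'}^2$ be the degeneracy maps. We first show that $\pi_l$
induces an isomorphism
\begin{equation}\label{mazur}
L_U/y_lL_U\cong L_{U'}^2 ,
\end{equation}
which is a form of Mazur's principle.

The map $(f,g)\mapsto f(q)+lg(q^l)$ from $C_{U'}^2$ to $C_U$ is injective
modulo~$2$. Otherwise lemma~\ref{multone} would give a non-zero form
modulo~$2$ with $a_1=0$ that is an eigenvector for the operators away
from~$l$. These generate the Hecke algebra, since $T_l$ is a trace, and so
no such form exists. Hence $\pi_l:L_U\to L_{U'}^2$ is onto. By duality,
$\iota_l$ is injective modulo~$2$ on the quotients $H/L$. Comparing ranks,
we find that its image is $(H_U/L_U)[y_l]$. So
$H_U[y_l]\to(H_U/L_U)[y_l]$ is onto, and $L_U/y_lL_U$ embeds into
$H_U/y_lH_U$ by the snake lemma.

As $\rb$ is absolutely irreducible, $H_U=M^2$ for a Hecke module~$M$, with
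$G_\QQ$ acting by the matrices of the representation. The matrix $\cN$ is
equivalent to $\mathrm{diag}(1,0)$, so the $I_l$-coinvariants of $H_U$ are
$M\oplus M/y_lM$. Their torsion is a summand of the component group of the
Jacobian at~$l$, tensored with~$\cO$. That group is Eisenstein (\cite{R2},
\cite{E2}), so the torsion is zero. Therefore $L_U/y_lL_U$ is torsion-free,
and (\ref{mazur}) follows by comparing ranks.

For $Y\subset Q$ put $y_Y=\prod_{v\in Y}y_v$. We claim that, for all
$U\supset Y$, the map
$$(\pi_v)_{v\in Y}:\ L_U/y_YL_U\longrightarrow
\bigoplus_{v\in Y}L_{U-\{v\}}^2$$
is injective modulo~$2$. This implies that its source $E_U$ is
torsion-free. For $Y=U=Q$ the proposition then follows from
lemma~\ref{multone}.

The claim is trivial for empty~$Y$. Assume it for $Y$, and let $l\in U-Y$.
The map $\iota_l$ commutes with the $\pi_v$ for $v\in Y$. By the claim and
Ihara's lemma, $\iota_l:E_{U'}^2\to E_U$ is injective modulo~$2$. Its image
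is thus $E_U[y_l]$, so $L_U[y_l]\to E_U[y_l]$ is onto. By the snake lemma
and~(\ref{mazur}), $\pi_l$ embeds $y_YL_U/y_ly_YL_U$ into $L_{U'}^2$. The
image is $y_YL_{U'}^2$, which is saturated by the claim for~$Y$. So this
embedding stays injective modulo~$2$. Together with the claim for~$Y$, this
proves the claim for $Y\cup\{l\}$.
\qed

\section{Proof of the principal result}

We first treat ordinary forms of higher weight.

\begin{thm}\label{ord}
Let $\rb$ be odd, absolutely irreducible and unramified at~$p$. In both
settings of section~3, the map $R\to\TT$ is an isomorphism.
\end{thm}

\pf
By proposition~\ref{modular} we must show that the fibre of $R$ is finite.

Suppose that $p$ is odd or that $\rb$ has non-solvable image. By
\cite{EGPZ}, theorem~4.2.1, the ring of deformations that are unramified
outside~$S$, have a fixed odd determinant and are semistable at $p$ with
fixed distinct Hodge--Tate weights is finite over~$\cO$. The hypotheses are
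that $\rb$ is absolutely irreducible over $\QQ(\zeta_p)$, has non-solvable
image if $p=2$, and is not exceptional if $p=5$; in the exceptional case
$\zeta_5$ lies in the field cut out by~$\rb$. They hold because $\rb$ is
unramified at~$p$. Take $\Lambda=\cO$, and for $\delta$ the Teichm\"uller
lift of $\det\rb$ times $\varepsilon^{3(p-1)}$. The ring $R_p$ is flat, and
unramified twisting shows that it remains flat when the whole determinant
is fixed. Its points in characteristic zero are ordinary, hence semistable.
So $R$ is finite over the ring just described.

There remains the case where $p=2$ and the image is solvable. By Dickson's
classification, $\rb$ is then dihedral. The fibre is finite if and only if
each of its points with values in a ring $\FF'[[t]]$ has constant trace. We
may therefore twist so that $\det\rb=1$, drop the conditions at odd primes,
and work in setting~(B) with $S'=\{2\}$. We use induction on~$S$.

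Both steps use lemma~\ref{crit} in the same way. Suppose that the local
rings at some odd primes are written as quotients of formally smooth rings
by $n$ equations $f_i=\sum_j a_{ij}x_j$ in all, where the total dimension
of the smooth rings is larger by~$n$. Use these smooth rings in
proposition~\ref{present}, lift the global relations, and reduce
modulo~$2$. This gives a ring $P$ for which $P/(f)$ is the fibre. If
$P/(x)$ is finite, the lifted relations and the $x_j$ together form a
system of parameters in a Cohen--Macaulay ring. Then $P$ satisfies the
hypotheses of lemma~\ref{crit}.

For $S=S_0\cup\{2\}$, take $Q$ from proposition~\ref{rigid}. Let $R_Q$ and
$\TT_Q$ be obtained by adding $Q$ to $S$ and~$S'$. In (\ref{yz}) take
$x_l=z_l$ and $f_l=y_lz_l$, so that $\Delta=\prod_{l\in Q}y_l$. Over
$\FF'[[t]]$ the equation $z_l=0$ makes $\rho(G_l)$ unipotent. So
$P/(x)=R^\st/2R^\st$ is finite by proposition~\ref{rigid}. By
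proposition~\ref{modular}, the ring $R^\st$ is flat and reduced, and its
points are points of $\TT_Q$ at which $\Delta\ne0$. Hence multiplication by
$\Delta$ is an injection $R^\st\to\TT_Q$. Its cokernel is torsion-free by
proposition~\ref{old}, so it is injective modulo~$2$. Lemma~\ref{crit}
gives $R_Q/2R_Q=\TT_Q/2\TT_Q$. Every point of $R$ gives a point of $R_Q$
after adjoining eigenvalues of Frobenius. So $R/2R$ is finite.

Now assume that $R=\TT$, and let $R'$, $\TT'$, $H'$ be obtained by adding a
prime $l$ to~$S$. The ring $R'_l$ classifies pairs
$(\varphi,\sigma)\in\GL_2\times\SL_2$ with
$\varphi\sigma\varphi^{-1}\sigma^{-l}=1$. Let the $x_j$ be the entries of
$\sigma-1$ other than the lower right one, and the $f_i$ the same entries
of $\varphi\sigma\varphi^{-1}\sigma^{-l}-1$. Then $R'/(x)=\TT$, and the
image of $\Delta$ in $\TT$ is
$$\det(\mathrm{Ad}\,\varphi-l\mid\mathfrak{sl}_2)
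=(1-l)\big((1+l)^2-T_l^2\big).$$
The combination of the three degeneracy maps given on forms by
$f\mapsto f(q)-(T_lf)(q^l)+lf(q^{l^2})$ defines a map $\pi:H'\to H$. Let
$\iota:H\to H'$ be its adjoint. Wiles' computation, which takes place in
characteristic zero, shows that $\pi\iota$ is a unit $u$ times the
displayed element (\cite{Wi}, chapter~2, and \cite{DDT}, section~4.4). On
$H'$ we then have $\iota\pi=u\Delta$, because both sides vanish on the
forms that are ramified at~$l$. By Ihara's lemma, $\iota$ is injective
modulo~$2$, and so $\pi$ is onto. If $\tau\in\TT$ satisfies
$\Delta\tau\in2\TT'$, it follows that $\tau H\subset2H$. Then
$\tau L\subset2L$, and $\tau\in2\TT$ by lemma~\ref{multone}. So
lemma~\ref{crit} shows that $R'/2R'$ is finite, and $R'=\TT'$ by
proposition~\ref{modular}.
\qed

Next we descend to weight one. For Katz forms we use level structures
$\mu_N\hookrightarrow E$, so that $q$-expansions are defined over the
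coefficient ring. For every $k\ge1$ the operator $T_p$ is induced by a
correspondence on the sheaf $\omega^k$ over $\ZZ_p$ (\cite{Co},
section~4.5, and \cite{BP}). On $q$-expansions it is
$U+p^{k-1}\langle p\rangle V$, where $U(\sum a_nq^n)=\sum a_{np}q^n$ and
$VF=F(q^p)$. The next lemma uses pole estimates of the kind found
in~\cite{BP}.

\begin{lem}\label{poles}
Let $A$ be a finite $\ZZ_p$-algebra and $p\nmid N$. Let $f$ be a section of
$\omega$ on the ordinary locus of $X_1(N)_A$ with $T_pf\in Af$. Then $f$
extends to $X_1(N)_A$.
\end{lem}

\pf
We may enlarge $N$ and assume that $N\ge5$. For a finite $\ZZ_p$-module
$M$, let $\cP(M)$ be the group of polar parts, at the supersingular points,
of rational sections of $\omega\otimes M$. The functor $\cP$ is exact, and
$T_p$ acts on it because the correspondence preserves the supersingular
locus.

Let $h$ be a rational section over $\FF_p$ whose largest pole order at
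these points is $j\ge1$. The Hasse invariant $\Ha$ has simple zeros, so
$Vh=h^p/\Ha$ has largest pole order $pj+1$. On the other hand, $\Ha^jh$ has
weight at least~$2$ and no supersingular pole. So $Uh=T_p(\Ha^jh)/\Ha^j$
has pole orders at most~$j$. Thus $T_p$ strictly increases the largest pole
order, and $\cP(\FF_p)$ has no non-zero finite $T_p$-stable subgroup.

The polar part of $f$ generates a finite $T_p$-stable $A$-submodule of
$\cP(A)$. Its $p$-torsion lies in $\cP(A[p])$, which is a sum of copies of
$\cP(\FF_p)$. So the submodule is zero.
\qed

Given $A$, we fix $m$ with $p^mA=0$ and put $k=1+2(p-1)p^m$. The Eisenstein
series $E_{k-1}$ has $q$-expansion $1$ in $A[[q]]$. Moreover
$\varepsilon^{k-1}=1$ in~$A$, and $T_p=U$ in weight $k$ over~$A$.

\begin{thm}\label{wtone}
Let $\rho:G_\QQ\to\GL_2(A)$ be odd with absolutely irreducible reduction,
and let $S$, $S'$, $N$ be as in section~3. Suppose that $\rho$ is
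unramified outside $S-\{p\}$ and has an unramified quotient character
$\mu_l$ at each $l\in S'-\{p\}$. Then there is a normalised eigenform in
$\cS_1(\Gamma_1(N),\det\rho,A)_\Katz$ with $a_l=\tr\rho(\Frob_l)$ for
$l\nmid N$, with $a_l=\mu_l(\Frob_l)$ for $l\in S'-\{p\}$, and with $a_l=0$
for $l\in S-S'$.
\end{thm}

\pf
The character $\epsilon=\det\rho$ factors through $(\ZZ/N\ZZ)^*$, because
it differs from the Teichm\"uller lift of $\det\rb$ by a tamely ramified
character. Let $F\in A[[q]]$ be the series obtained from the $a_l$ and
$\epsilon$ by the Hecke recursions in weight one. By the $q$-expansion
principle we may enlarge the residue field. Put
$$B=A[X]/(X^2-a_pX+\epsilon(p)).$$
Then $\Frob_p\mapsto X$ is an unramified quotient character of
$\rho\otimes B$ at~$p$. So each local factor of $B$ receives a map from a
ring $R$ in setting~(A). By theorem~\ref{ord} and the duality between Hecke
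algebras and cusp forms, we get a normalised eigenform of weight $k$ and
level $N$ over $B$ with $T_p$-eigenvalue~$X$. Its $q$-expansion is
\begin{equation}\label{double}
F-(a_p-X)\,VF .
\end{equation}
Since $B=A\oplus AX$, both $VF$ and $F$ are $q$-expansions of cusp forms of
weight $k$ over~$A$. Dividing the second form by $E_{k-1}$, we obtain a
cuspidal section $f$ of $\omega$ on the ordinary locus, with
character~$\epsilon$ and $q$-expansion~$F$. The $q$-expansion shows that it
is an eigenform for all Hecke operators. By lemma~\ref{poles} it is a Katz
cusp form.
\qed

{\bf Proof of theorem \ref{main}.}
For (a), apply theorem~\ref{wtone} with $S$ the set of primes dividing
$pN_\rho$, and with $S'$ consisting of $p$ and the primes for which
$n_l=\sw_l+1$.

For (b), let $f$ have $q$-expansion $F$ and character~$\epsilon$. We have
$N\ge5$, since otherwise $f^N$ divided by the discriminant form would be
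holomorphic of negative weight. So Katz cusp forms of weight $k$ lift to
characteristic zero. The series $F$ and $UF=a_pF-\epsilon(p)VF$ are
$q$-expansions in weight~$k$. Hence (\ref{double}) is a normalised
eigenform of weight $k$ over~$B$, with $T_p$-eigenvalue~$X$. A residually
absolutely irreducible representation is determined by its trace, so
$\rho\otimes B$ is a specialisation of the representation over the Hecke
algebra of weight $k$ and level~$N$.

In particular $\rho$ is odd and unramified outside $Np$. By the facts
recalled before proposition~\ref{modular}, a prime $l\mid N$ occurs in $N$
with exponent at least $\sw_l+1$, and in the case of equality
$\Frob_l\mapsto a_l(f)$ is a quotient character. So $N_\rho$ divides~$N$.
Finally, $\Frob_p\mapsto X$ is an unramified quotient character at~$p$.
Thus
$$\det\big((\rho(g)-1)x,\ (\rho(\Frob_p)-X)x'\big)=0$$
for all $g\in I_p$ and $x,x'\in A^2$. The coefficient of $X$ gives
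$\rho(g)=1$. This last step is the doubling argument of \cite{W2}
and~\cite{CG}.
\qed

\section{The Hecke algebra of weight one}

Let $\rb:G_\QQ\to\GL_2(\FF)$ be as in section~3. Let $\Sigma$ be a finite
set of primes that contains the ramified primes but not~$p$, and put
$N=\prod_{l\in\Sigma}l^{\sw_l+2}$. Let $R_1$ be the universal ring of odd
deformations of $\rb$ that are unramified outside~$\Sigma$. Consider the
$\cO$-algebra generated by all Hecke and diamond operators on
$\cS_1(\Gamma_1(N),\cO[1/p]/\cO)_\Katz$. Let $\TT_1$ be its local factor
belonging to the character $\det\rb$ and to the eigenvalues
$\tr\rb(\Frob_l)$ for $l\notin\Sigma$ and $0$ for $l\in\Sigma$.

\begin{thm}\label{RT}
For every prime $p$ there is an isomorphism $R_1\cong\TT_1$ that sends the
trace of $\Frob_l$ to $T_l$ for all $l\notin\Sigma$.
\end{thm}

\pf
By the $q$-expansion principle, $\TT_1$ is finite over~$\cO$, and its maps
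to a finite local $\cO$-algebra $A$ correspond to the normalised eigenforms
over $A$ with the given residual eigenvalues. Theorem~\ref{wtone}, with
$S'=\{p\}$, attaches such a form to each $A$-point of~$R_1$. This is
functorial in~$A$, and injective because traces determine deformations.

Conversely, given such a form $f$, the eigenform (\ref{double}) defines on
each local factor of $B$ a point of an algebra $\TT$ in setting~(A). So
$a_l(f)=0$ for $l\in\Sigma$, and $f$ has a Galois representation $\rho$
over~$A$. By theorem~\ref{main}(b), $\rho$ is a point of~$R_1$. As $X$ is a
root of the characteristic polynomial of $\rho(\Frob_p)$, we also have
$a_p(f)=\tr\rho(\Frob_p)$. So $f$ is the form attached to~$\rho$.
\qed

We obtain a case of Boston's strengthening of the unramified
Fontaine--Mazur conjecture. For odd $p$, results of this type go back to
Buzzard and Taylor \cite{BT} and to \cite{CG}. Here $p=2$ is allowed.

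\begin{cor}
Let $A$ be a complete Noetherian local ring with finite residue field of
characteristic~$p$. Let $\rho:G_\QQ\to\GL_2(A)$ be continuous, odd,
ramified at finitely many primes and unramified at~$p$, with absolutely
irreducible reduction. Then $\rho$ has finite image.
\end{cor}

\pf
It suffices to treat the universal representation over $R_1=\TT_1$. This
ring embeds into $\TT_1[1/p]\times\TT_1/p^m\TT_1$ for large~$m$. The second
factor is finite. The first is a product of fields belonging to classical
eigenforms of weight one, whose representations have finite image by the
theorem of Deligne and Serre.
\qed

\end{document}
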